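\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[The minimal nodal volume of harmonic functions]
{Sharp dimensional bounds for the minimal \\ nodal volume of harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma_n$ be the best constant in Nadirashvili's conjecture, that is, the least volume of the nodal set of a harmonic function in the unit ball of $\R^n$ which vanishes at the center. We show that $(c/n)^n\le \sigma_n/\omega_{n-1}\le (C/n)^n$, where $\omega_{n-1}$ is the volume of an equatorial disk and $c,C$ are absolute constants. The lower bound comes from a Dong-type identity and growth estimates along random lines, and the upper bound from a quantitative Runge construction.
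\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the smallest possible size of the nodal set
$$Z_u=\{x\in B_1:\, u(x)=0\}$$
of a real function $u\not\equiv0$ on the unit ball $B_1\subset\R^n$, $n\ge3$, which satisfies
\begin{equation}\label{1.1}
\begin{cases}
\Delta u=0\quad\text{in } B_1,\\
u(0)=0.
\end{cases}
\end{equation}
Writing $|Z_u|$ for its $(n-1)$-dimensional Hausdorff measure, we define the minimal nodal volume by
$$\sigma_n=\inf\{|Z_u|:\ u\not\equiv0\text{ solves }\eqref{1.1}\}.$$
Linear functions show that $\sigma_n\le\omega_{n-1}$, where $\omega_k$ is the volume of the unit ball in $\R^k$. In the plane the maximum principle shows that they are optimal.

Nadirashvili~\cite{N} conjectured that $\sigma_3>0$. This was proved, in all dimensions, by Logunov~\cite{L}, and it was the main step in his proof of the lower bound in Yau's conjecture on the nodal sets of eigenfunctions. The lower bound had been known for analytic metrics from the work of Donnelly and Fefferman~\cite{DF}.

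There have since been several refinements. If
$$M(r)=\sup_{B_r}|u|,$$
then Logunov, Priya and Sartori~\cite{LPS} bounded $|Z_u|$ from below by the power $1-\e$ of the doubling index $\log(M(1/2)/M(1/4))$, and Wang~\cite{W} recently obtained the linear bound
\begin{equation}\label{1.2}
|Z_u|\ge c_n\log\frac{M(1/2)}{M(1/4)},
\end{equation}
together with a new proof that $\sigma_n>0$. Kokarev~\cite{K} took up the problem of the best constant. He showed that the infimum defining $\sigma_n$ is attained and that
$$\sigma_n<\omega_{n-1}$$
(our $\sigma_n$ is his $\sigma_{n-1}$).

These results leave open how large $\sigma_n$ is. The constants in \cite{L}, \cite{LPS} and \cite{W} depend on $n$ in an unspecified way, and to our knowledge there has been no explicit lower bound for the ratio $\sigma_n/\omega_{n-1}$, nor any determination of its rate of decay. We shall show that it decays faster than any exponential, and we shall find the order of its $n$-th root.

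\begin{theorem}\label{thm1}
There are absolute constants $c,C>0$ such that for every $n\ge3$
\begin{equation}\label{1.3}
\Bigl(\frac cn\Bigr)^n\omega_{n-1}\le\sigma_n\le\Bigl(\frac Cn\Bigr)^n\omega_{n-1}.
\end{equation}
In particular, $\log(\omega_{n-1}/\sigma_n)=n\log n+O(n)$.
\end{theorem}

The lower bound is contained in the next result, which also gives \eqref{1.2} with a constant of the same size.

\begin{theorem}\label{thm2}
There is an absolute constant $c>0$ such that, if $u\not\equiv0$ solves \eqref{1.1} and $0<r<1$, then
\begin{equation}\label{1.4}
|Z_u|\ge\Bigl(\frac cn\Bigr)^n\omega_{n-1}\Bigl(1+(1-r)^{n-1}\log\frac{M(r)}{M(1/(8n))}\Bigr).
\end{equation}
\end{theorem}

We also learn that the minimizers of \cite{K} are very far from linear. Their growth is doubly exponential in the dimension.

\begin{corollary}\label{cor}
There are absolute constants $c,C>0$ such that, if $n$ is large and $u\not\equiv0$ solves \eqref{1.1} with $|Z_u|\le2\sigma_n$, then
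$$e^{cn}\le\log\frac{M(1/2)}{M(1/(8n))}\le e^{Cn}.$$
\end{corollary}

Let us indicate which parts of the argument come from earlier work. We convert bounds for $u$ and $\nabla u$ into nodal volume by means of an identity of the type introduced by Dong~\cite{Dong}, as was done by Sogge and Zelditch~\cite{SZ} and, for harmonic functions, by Sogge, Wang and Zhu~\cite{SWZ}. The use of holomorphic extension to control growth near most points is due to Donnelly and Fefferman~\cite{DF}. Balls of stable growth were introduced in \cite{LPS}. The idea of finding zeros in such a ball by showing that $|\nabla u|/|u|$ is often large is Wang's, and Lemma~\ref{slope} below is a version of \cite[Corollary~2.2]{W}, with a direct proof in place of a compactness argument. A weighted maximum of the frequency, similar to the one in our last section, also appears in \cite{W}.

The new difficulty is that we can afford to lose only a factor $C^n$ in a ball of stable growth, so that no length may be changed by a power of $n$. Two devices take care of this. We locate zeros with a Hardy inequality for a Gaussian measure, since the pointwise gradient estimate for positive harmonic functions would cost a factor $n$ in the distance to the nodal set. We then control the growth of $u$ near these zeros using lines with Gaussian directions. We shall not use any of the lower bounds quoted above.

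In what follows, constants never depend on $n$ unless this is stated. Since $2\omega_{n-1}/n\le\omega_n\le2\omega_{n-1}$, we may interchange $\omega_n$ and $\omega_{n-1}$ in our estimates.

\section{A Dong-type identity for harmonic functions}

Let $u\not\equiv0$ be harmonic in a ball, and let $Z$ be its zero set. For smooth $f$ with compact support in the ball one has the identity
\begin{equation}\label{2.1}
\int|u|\,\Delta f\,dx=2\int_Z f\,|\nabla u|\,dS
\end{equation}
(cf.\ \cite{SZ} and \cite[\S2]{SWZ}). Indeed, $\Delta|u|$ is a positive measure supported on $Z$, and the Gauss--Green formula identifies it with $2|\nabla u|\,dS$ away from the set $\Sigma$ where $u=|\nabla u|=0$. If $x\in\Sigma$, then $u=O(t^2)$ on $B_{2t}(x)$, and testing against a cutoff shows that $B_t(x)$ has mass $O(t^n)$, locally uniformly in $x$. As $\Sigma$ is a Lebesgue null set, it carries no mass.

The identity gives a lower bound which is inversely proportional to the doubling constant.

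\begin{proposition}\label{local}
Suppose that $u\not\equiv0$ is harmonic in $B_{4\rho}(z)$, that $u(z)=0$, and that $\sup_{B_{4\rho}(z)}|u|\le K\sup_{B_\rho(z)}|u|$. Then
\begin{equation}\label{2.2}
|Z\cap B_{2\rho}(z)|\ge6^{-n}K^{-1}\omega_n\,\rho^{n-1}.
\end{equation}
\end{proposition}

To prove this we may assume that $z=0$, $\rho=1$ and $\sup_{B_1}|u|=1$. Let $m(t)$ be the mean of $|u|$ over $\partial B_t$. The Poisson kernel of $B_2$ with respect to normalized surface measure, $P(x,y)=2^{n-2}(4-|x|^2)|x-y|^{-n}$, lies between $3^{-n}$ and $2^n$ when $|x|\le1$. The upper bound gives $m(2)\ge2^{-n}$. Since $u$ has mean zero on $\partial B_2$, it is also reproduced by the kernel $P-3^{-n}$, which is nonnegative for $|x|\le1$ and has mean $1-3^{-n}$ over $x\in\partial B_1$. Hence $m(1)\le(1-3^{-n})m(2)$. By \eqref{2.1} and Jensen's formula for the subharmonic function $|u|$, we conclude that
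$$6^{-n}\le m(2)-m(1)=\int_1^2\frac{2}{n\omega_nt^{n-1}}\int_{Z\cap B_t}|\nabla u|\,dS\,dt\le\frac2{n\omega_n}\int_{Z\cap B_2}|\nabla u|\,dS.$$
The interior gradient estimate \cite[\S2.7]{GT} gives $|\nabla u|\le nK/2$ on $B_2$, and \eqref{2.2} follows.

We shall need one more consequence of Green's formula, the logarithmic estimate familiar from Moser's work~\cite{M}. If $\phi$ is Lipschitz and has compact support in $\{u\ne0\}$, then multiplying $\Delta u=0$ by $\phi^2/u$ gives $\int\phi^2|\nabla u|^2/u^2=2\int\phi\,\nabla\phi\cdot\nabla u/u$. By Schwarz's inequality, we obtain the Hardy inequality
\begin{equation}\label{2.3}
\int\phi^2\,\frac{|\nabla u|^2}{u^2}\,dx\le4\int|\nabla\phi|^2\,dx.
\end{equation}

\section{Estimates along lines}

We first note that the restriction of a harmonic function to a line has a holomorphic extension of controlled size.

\begin{lemma}\label{ext}
Let $u$ be harmonic in $B_{96}(y)$, with $|u|\le M$, and let $|V|\le3$. Then $t\mapsto u(y+tV)$ extends holomorphically to the disk $|\zeta|<16$, where it is bounded by $e^nM$.
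\end{lemma}

\begin{proof}
Expand $u(y+z)=\sum p_k(z)$ in homogeneous harmonic polynomials. The spherical harmonics of degree $k$ form a space of dimension $d_k\le\binom{n+k-1}k\le2^{n+k-1}$, and their sup norms are at most $\sqrt{d_k}$ times their quadratic means. Thus $|p_k(z)|\le\sqrt{d_k}\,M(|z|/96)^k$, and for $|\zeta|<16$
\[\sum_k|\zeta^kp_k(V)|\le2^{(n-1)/2}M\sum_k2^{-k/2}\le e^nM.\qedhere\]
\end{proof}

In the next two lemmas $I=[-1,1]$, and $f\not\equiv0$ is a holomorphic function in $|\zeta|<16$ satisfying
\begin{equation}\label{3.1}
\sup|f|\le e^N|f(x_0)|\quad\text{for some }x_0\in I\text{ and }N\ge1.
\end{equation}
The first is an estimate of Cartan type, and it says that $f$ varies at a rate $O(N)$ near most points. The second says that this rate is often attained if $f$ decays along $I$.

\begin{lemma}\label{growth}
For each $0<\e<1$ there is a $T=T(\e)\ge1$ such that, for all $x\in I$ outside a set of measure at most $\e$,
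\begin{gather}
|f(x)|\ge e^{-TN}|f(x_0)|,\label{3.2}\\
\frac{|f^{(k)}(x)|}{k!}\le e^{2k}\max\Bigl(1,\frac{TN}{\sqrt k}\Bigr)^k|f(x)|,\qquad k=1,2,\dots.\label{3.3}
\end{gather}
\end{lemma}

\begin{lemma}\label{slope}
For each $0<\beta<1$ there is a $0<\kappa<1$ with the following property. If $x_0=0$ and $|f|\le e^{-\beta N}|f(0)|$ on $J=[3/8,1/2]$, then the set $\{x\in I:\,|f'(x)|\ge\kappa N|f(x)|\}$ has measure at least $\kappa$.
\end{lemma}

Both proofs use the same factorization. Let $a_1,\dots,a_\nu$ be the zeros of $f$ in $|\zeta-x_0|\le5$, repeated according to multiplicity. Jensen's formula in $|\zeta-x_0|<15$ gives $\nu\le N/\log3\le N$. The product $\prod(\zeta-a_j)$ has modulus at least $10^\nu$ on the boundary of the larger disk and at most $5^\nu$ at $x_0$. So, by the maximum principle, we have
$$f(\zeta)=e^{g(\zeta)}\prod_{j=1}^\nu(\zeta-a_j),\qquad\re g\le\re g(x_0)+N,\qquad\text{in }|\zeta-x_0|<5.$$
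The Borel--Carath\'eodory inequality then gives $|g'|\le3N$ for $|\zeta-x_0|\le3$, and in particular for $|\zeta|\le2$. Let $b_j$ be whichever of $a_j$, $\bar a_j$ lies in the closed lower half-plane, and put
$$h(\zeta)=i\sum_{j=1}^\nu\frac1{\zeta-b_j}.$$
In the upper half-plane $\re h$ is $\pi$ times a sum of $\nu$ Poisson kernels, and so $\re h\ge0$ there.

\begin{proof}[Proof of Lemma~\ref{growth}]
For $x\in I$ we have
$$\log\Bigl|\frac{f(x)}{f(x_0)}\Bigr|\ge-6N-\nu\log5-\sum_j\log^+\frac1{|x-a_j|}.$$
The last sum has integral at most $2N$ over $I$, which gives \eqref{3.2} outside a set of measure $\e/4$.

Next, $\re\sqrt h\ge\sqrt{|h|/2}$ is a nonnegative harmonic function in the upper half-plane, and so it dominates the Poisson integral of its boundary values. Since $|h(i)|\le N$, it follows that $\int_I|h|^{1/2}dx\le9\sqrt N$. For real $x$, the sums $\sum(x-a_j)^{-1}$ and $\sum(x-b_j)^{-1}$ have the same real part, and the imaginary parts of the terms in the second sum all have one sign. Therefore, outside another set of measure $\e/4$,
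$$\Bigl|\sum_j\frac1{x-a_j}\Bigr|\le|h(x)|\le C_\e N.$$
Finally, if we remove the intervals $|x-\re a_j|<\e/(8N)$, then $\sum|x-a_j|^{-2}$ has integral at most $16N^2/\e$ over the rest of $I$. It is therefore at most $64N^2/\e^2$ outside a set of measure $\e/2$.

At the remaining points we apply $\log|1+w|\le\re w+|w|^2/2$ with $w=\zeta/(x-a_j)$. If $T$ is large, this gives
$$\log\Bigl|\frac{f(x+\zeta)}{f(x)}\Bigr|\le C_\e\bigl(N|\zeta|+N^2|\zeta|^2\bigr)\le1+T^2N^2|\zeta|^2,\qquad|\zeta|\le1.$$
Cauchy's inequality on the circle of radius $\min(1,\sqrt k/(TN))$ yields \eqref{3.3}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{slope}]
In the upper half of the unit disk set
$$U(\zeta)=\re g(\zeta)+\sum_j\log|\zeta-b_j|,\qquad G=4N+ig'+h.$$
Then $U=\log|f|$ on $I$, and $G=4N+U_y+iU_x$, where $\zeta=x+iy$. Moreover,
\begin{equation}\label{3.4}
\re G\ge N,\qquad\int_0^{1/2}\re G(x+iy)\,dx\le\tfrac72N+\pi\nu\le7N,\quad0<y\le\tfrac14.
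\end{equation}
Suppose that the conclusion fails for a small $\kappa$. Then the harmonic function $\arg G$, which is bounded by $\pi/2$, has boundary values of size at most $\kappa$ on $I$ outside a set of measure $\kappa$. Seen from $x+iy$, with $0\le x\le1/2$ and $0<y\le1/4$, this set has harmonic measure at most $\kappa/(\pi y)$, and the semicircle has harmonic measure at most $Cy$. From now on let $y=\sqrt\kappa$. We find that $|\arg G(x+iy)|\le Cy$, and hence that $|U_x|\le Cy\re G$ at these points. By \eqref{3.4}, the oscillation of $U(\,\cdot\,+iy)$ on $[0,1/2]$ is at most $CNy$.

Since $-3N\le U_y\le\re G$, we can now use \eqref{3.4} once more to get
\begin{align*}
\log|f(0)|\le U(iy)+3Ny&\le8\int_JU(x+iy)\,dx+CNy\\
&\le8\int_J\log|f(x)|\,dx+C'Ny\le\log|f(0)|-\beta N+C'Ny.
\end{align*}
This is impossible if $C'\sqrt\kappa<\beta$.
\end{proof}

To pass from typical directions to all directions we shall use the following elementary inequality of Remez type. For other dimension-free estimates obtained by restriction to lines, see \cite{CW} and \cite{NSV}.

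\begin{lemma}\label{remez}
Let $W$ be a Gaussian vector in $\R^n$, with any mean and with covariance $\lambda^2\,\mathrm{Id}$, $\lambda>0$. If $p$ is a homogeneous polynomial of degree $k\ge1$, and $|p(W)|\le L$ with probability at least $1/2$, then
$$|p(z)|\le L\,(e^2|z|/\lambda)^k,\qquad z\in\R^n.$$
\end{lemma}

\begin{proof}
Fix a unit vector $\theta$ with $p(\theta)\ne0$, and write $W=W'+\lambda t\theta$, where $t$ is a standard normal variable independent of $W'$. Then $p(W)=p(\theta)\lambda^k\prod_{j=1}^k(t-c_j)$, with complex numbers $c_j$ depending only on $W'$. Given $W'$, each $\log^+(1/|t-c_j|)$ has expectation at most $2/\sqrt{2\pi}<1$. By Markov's inequality, $|p(W)|\ge|p(\theta)|\lambda^ke^{-2k}$ with probability greater than $1/2$. This event meets the one in the statement, and so $|p(\theta)|\le L(e^2/\lambda)^k$.
\end{proof}

\section{Nodal volume in balls of stable growth}

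The main estimate is the following one. The point is that its constant is only exponentially small in $n$.

\begin{proposition}\label{main}
For each $0<\beta<1$ there are constants $c_0>0$ and $C_0\ge1$, depending only on $\beta$, with the following property. Let $u\not\equiv0$ be harmonic in $B_{100w}(a)$, let $|b-a|=w$, and suppose that for some $N\ge C_0n$
\begin{equation}\label{4.1}
\sup_{B_{100w}(a)}|u|\le e^N|u(a)|,\qquad\sup_{B_{w/2}(b)}|u|\le e^{-\beta N}|u(a)|.
\end{equation}
Then the zero set $Z$ of $u$ satisfies
\begin{equation}\label{4.2}
|Z\cap B_{100w}(a)|\ge c_0^n\,\omega_n\,Nw^{n-1}.
\end{equation}
\end{proposition}

We may assume that $a=0$, $w=1$ and $|u(0)|=1$. Throughout this section constants depend only on $\beta$. By Lemma~\ref{ext}, each of the functions $u(y+\zeta V)$ with $|y|,|V|\le3$ is holomorphic and bounded by $e^{2N}$ in $|\zeta|<16$. Let $p_k(x,z)$ be the term of degree $k$ in the expansion
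$$u(x+z)=\sum_{k\ge0}p_k(x,z),$$
which converges for $|x|\le3$ and $|z|<96$. Let $\kappa$ be the constant that Lemma~\ref{slope} associates with $\beta/2$. For constants $C_1,T_1\ge1$ to be chosen, let $E$ be the set of points $x\in B_3$ at which $u(x)\ne0$ and
\begin{gather}
|\nabla u(x)|\ge\tfrac12\kappa N|u(x)|,\label{4.3}\\
|p_k(x,z)|\le(C_1\sqrt n\,|z|)^k\max\Bigl(1,\frac{T_1N}{\sqrt k}\Bigr)^k|u(x)|,\qquad z\in\R^n,\ k\ge1.\label{4.4}
\end{gather}

Our first task is to show that $E$ is large for some Gaussian measure. Put $\e=\kappa/40$ and $\delta^2=\e/128$. Take four independent random variables: $\tau$ and $s$, which are uniform on $I$, and $\xi$ and $\eta$, which are centered Gaussian vectors with covariance $(\delta^2/n)\,\mathrm{Id}$. Set
$$V=2b+\xi+s\eta,\qquad X=\tau V.$$
By Chebyshev's inequality, the event $\Omega=\{|\xi|\le1/8,\ |\eta|\le1/8\}$ has probability at least $1-\e$. On $\Omega$ we have $|V|\le9/4$, and $tV\in B_{1/2}(b)$ for $t\in J$. Thus Lemma~\ref{slope} applies to $u(\zeta V)$, with $2N$ and $\beta/2$ in place of $N$ and $\beta$. Integrating in $\tau$ first, we see that
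\begin{equation}\label{4.5}
\mathbb P\bigl(\Omega\text{ holds and }X\text{ satisfies }\eqref{4.3}\bigr)\ge(1-\e)\kappa/2\ge\kappa/4.
\end{equation}

We next apply Lemma~\ref{growth} twice, with $T=T(\e)$. Applied to $u(\zeta V)$, it shows that $|u(X)|\ge e^{-2TN}$ on $\Omega$, apart from an event of probability at most $\e/2$. For the second application we fix $\tau,\xi,\eta$ and consider
$$f(\zeta)=u\bigl(\tau(2b+\xi)+\zeta\tau\eta\bigr),\qquad\text{for which}\quad f^{(k)}(s)/k!=p_k(X,\tau\eta).$$
Either $|f|<e^{-2TN}$ on all of $I$, in which case every $s$ is in the event already discarded, or \eqref{3.1} holds with $(2+2T)N$ in place of $N$. So we take $T_1=(2+2T)T$ and integrate in $s$ first. It follows that, with probability at least $1-2\e$, the event $\Omega$ holds, $u(X)\ne0$, and
\begin{equation}\label{4.6}
|p_k(X,\tau\eta)|\le e^{2k}\max\Bigl(1,\frac{T_1N}{\sqrt k}\Bigr)^k|u(X)|\qquad\text{for all }k\ge1.
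\end{equation}

Now condition on $(\tau,s,V)$, which determines $X$. By Markov's inequality, the event just described has conditional probability at least $1/2$, except on an event of probability at most $4\e$. The conditional law of $\tau\eta$ is Gaussian with covariance
$$\frac{\tau^2\delta^2}{n(1+s^2)}\,\mathrm{Id}.$$
If $|\tau|\ge\e$, Lemma~\ref{remez} therefore turns \eqref{4.6} into \eqref{4.4} at $x=X$, with $C_1=\sqrt2\,e^4/(\e\delta)$. Combining this with \eqref{4.5} gives
$$\mathbb P(X\in E,\ |\tau|\ge\e)\ge\kappa/4-5\e=\kappa/8.$$
For fixed $\tau\ne0$ and $s$, the vector $X$ is Gaussian with covariance $\tau^2\delta^2(1+s^2)n^{-1}\mathrm{Id}$. Consequently there is a Gaussian density $\gamma$ on $\R^n$, with covariance $\lambda^2\,\mathrm{Id}$, such that
\begin{equation}\label{4.7}
\int_E\gamma\,dx\ge\kappa/8,\qquad\lambda\ge\e\delta/\sqrt n.
\end{equation}

The next step is to see that much of $E$ lies within $O(1/N)$ of the nodal set. Let $d(x)$ be the distance from $x$ to $Z$, and let $r=A/N$, where $A$ is a large constant. Put $\psi=\min(1,(2d/r-1)_+)$, and let $\chi=\min(1,(4-|x|)_+)$. We use \eqref{2.3} with $\phi=\chi\psi\sqrt\gamma$. Since $\int|\nabla\sqrt\gamma|^2=n/(4\lambda^2)$, we obtain from \eqref{4.3} and \eqref{4.7}
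$$\frac{\kappa^2N^2}4\int_{E\cap\{d\ge r\}}\gamma\,dx\le12\Bigl(1+\frac{4N^2}{A^2}+\frac{n^2}{4\e^2\delta^2}\Bigr).$$
As $N\ge C_0n$, we can fix $A$, and then $C_0$, so that the integral is at most $\kappa/16$. We also take $C_0$ so large that
\begin{equation}\label{4.8}
5C_1\sqrt n\,r\le1/2.
\end{equation}
The set $E'=E\cap\{d<r\}$ then has $\gamma$-measure at least $\kappa/16$. We have $\gamma\le(2\pi\lambda^2)^{-n/2}$, and also $(2\pi/n)^{n/2}=\int e^{-n|x|^2/2}dx\ge e^{-n/2}\omega_n$. Therefore
\begin{equation}\label{4.9}
\vol(E')\ge\frac\kappa{16}(2\pi\lambda^2)^{n/2}\ge c^n\omega_n.
\end{equation}

It remains to use the Dong-type bound near each $x\in E'$. Let $Q=5C_1T_1A\sqrt n$. Since $(2Q/\sqrt k)^{2k}\le(4Q^2)^k/k!\le e^{4Q^2}$, it follows from \eqref{4.4} and \eqref{4.8} that
$$\sup_{B_{5r}(x)}|u|\le\Bigl(2+\sum_{k\ge1}(Q/\sqrt k)^k\Bigr)|u(x)|\le\bigl(2+e^{2Q^2}\bigr)|u(x)|\le C^n|u(x)|.$$
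Choose $z\in Z$ with $|z-x|<r$. Then $x\in B_r(z)$ and $B_{4r}(z)\subset B_{5r}(x)$, so Proposition~\ref{local} applies with $\rho=r$ and $K=C^n$. It gives
$$|Z\cap B_{3r}(x)|\ge(6C)^{-n}\omega_nr^{n-1},\qquad x\in E'.$$
Integrating over $E'$ and using Fubini's theorem, we get
$$\omega_n(3r)^n\,|Z\cap B_4|\ge(6C)^{-n}\omega_nr^{n-1}\vol(E').$$
In view of \eqref{4.9} and $r=A/N$, this is \eqref{4.2}, and Proposition~\ref{main} is proved.

\section{Harmonic functions with small nodal sets}

We now prove the upper bound in \eqref{1.3}. We shall start with a Newtonian potential whose pole is at distance $2/n$ from the origin, and push the pole out of the ball along a tube of radius $O(1/n)$, as in Runge's theorem. Harmonic functions which are bounded outside a thin region were used in a similar way in \cite{NPS} and \cite{W} to produce small positivity sets.

Write $x=(t,y)\in\R\times\R^{n-1}$ and $e_1=(1,0)$. Put $w=1/n$, and let
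$$\mathcal T=\{(t,y):\,t>-7w,\ |y|<10w\},\qquad S=\{\zeta\in\mathbb C:\,\re\zeta\ge w,\ |\im\zeta|\le2w\}.$$
For real $\zeta$ consider
$$k_x(\zeta)=w^{n-2}|x-\zeta e_1|^{2-n}=w^{n-2}\bigl((\zeta-t-i|y|)(\zeta-t+i|y|)\bigr)^{(2-n)/2}.$$
The points $t\pm i|y|$ are at distance at least $8w$ from the convex set $S$ if $x\notin\mathcal T$, and at distance $w$ if $x=0$. In both cases $k_x$ extends holomorphically to a neighborhood of $S$, and $|k_x|\le1$ on $S$. Moreover,
\begin{equation}\label{5.1}
k_0(2w)=2^{2-n},\qquad0<k_x(2w)\le8^{2-n}\quad\text{if }x\notin\mathcal T.
\end{equation}

Next, let
$$\varphi(z)=2+w\log(1-z),\qquad q=1-e^{2-2n},\qquad R=1-e^{1-2n}.$$
Then $\varphi$ maps the disk $|z|\le R$ into $S$, and we have $\varphi(0)=2$, $\varphi(q)=2w$ and $q/R\le1-e^{-2n}$. For $x\ne2e_1$, let $c_j(x)$ be the $j$-th Taylor coefficient of $k_x\circ\varphi$ at $z=0$, and define
$$v(x)=\sum_{j<D}c_j(x)q^j,\qquad D=\lceil5ne^{2n}\rceil.$$
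This is a real linear combination of the derivatives $\partial_t^l|x-2e_1|^{2-n}$, $l<D$. So $v$ is harmonic in $\R^n\setminus\{2e_1\}$, and
\begin{equation}\label{5.2}
v(x)=P(x)\,|x-2e_1|^{-(n+2D-4)},
\end{equation}
where $P$ is a polynomial of degree at most $2D-2$. If $x=0$ or $x\in\R^n\setminus\mathcal T$, Cauchy's inequality gives $|c_j(x)|\le R^{-j}$, and hence
$$|v(x)-k_x(2w)|\le\sum_{j\ge D}(q/R)^j\le e^{2n}\exp(-De^{-2n})\le e^{-3n}\le8^{2-n}.$$
By \eqref{5.1}, we conclude that $v(0)\ge3\cdot8^{2-n}$, while $v\le2\cdot8^{2-n}$ outside $\mathcal T$.

Thus $u=v-v(0)$ is a nontrivial solution of \eqref{1.1}, and $Z_u$ is contained in the convex cylinder $\mathcal K=\{|t|\le1,\ |y|\le10/n\}$. By \eqref{5.2}, $Z_u$ also lies in the zero set of
$$P(x)^2-v(0)^2|x-2e_1|^{2(n+2D-4)},$$
a polynomial of degree exactly $2(n+2D-4)$. So almost every line which meets $\mathcal K$ contains at most $2(n+2D-4)$ points of $Z_u$, while it meets $\partial\mathcal K$ twice. Crofton's formula \cite[3.2.26]{F} now gives
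\begin{align*}
|Z_u|&\le(n+2D-4)\,|\partial\mathcal K|\\
&=2(n+2D-4)\,\omega_{n-1}\Bigl[\Bigl(\frac{10}n\Bigr)^{n-1}+(n-1)\Bigl(\frac{10}n\Bigr)^{n-2}\Bigr]\le\Bigl(\frac Cn\Bigr)^n\omega_{n-1},
\end{align*}
as desired.

\section{Conclusion}

To prove the lower bounds we only have to find a ball in which one of our two propositions applies. Let $u\not\equiv0$ solve \eqref{1.1}, and assume for the moment that it is harmonic near $\overline{B_1}$. Let $C_0$ be the constant in Proposition~\ref{main} for $\beta=1/801$. For an integer $\ell\ge2$, put
$$H(r)=\log\frac{M(r)}{M(1/(8\ell))},\qquad\Lambda=\max_{0<r\le1}(1-r)^{\ell-1}H(r).$$
Since $M$ is strictly increasing, the maximum is positive and is attained at some $r_0\in(1/(8\ell),1)$. Let $N=H(r_0)\ge\Lambda$. We shall use the inequality $(1-\frac1{2\ell})^{\ell-1}\ge\frac12$.

If $\Lambda\le C_0n$, then $H(1/(2\ell))\le2C_0n$. So Proposition~\ref{local}, with $z=0$, $\rho=1/(8\ell)$ and $K=e^{2C_0n}$, yields
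\begin{equation}\label{6.1}
|Z_u|\ge c^n\omega_n\,\ell^{1-n}.
\end{equation}

If $\Lambda>C_0n$, let $w=(1-r_0)/(200\ell)$, which is less than $r_0$. By the choice of $r_0$,
\begin{align*}
H(r_0+100w)&\le N\Bigl(1-\frac1{2\ell}\Bigr)^{1-\ell}\le2N,\\
H(r_0-w/2)&\le N\Bigl(1+\frac1{400\ell}\Bigr)^{1-\ell}\le N-\frac N{801}.
\end{align*}
Choose $a\in\partial B_{r_0}$ with $|u(a)|=M(r_0)$, and let $b=(1-w/r_0)a$. Then $B_{100w}(a)\subset B_{r_0+100w}\subset B_1$ and $B_{w/2}(b)\subset B_{r_0-w/2}$, and so \eqref{4.1} holds. Proposition~\ref{main} gives
\begin{equation}\label{6.2}
|Z_u|\ge c^n\omega_n\,\ell^{1-n}\,N(1-r_0)^{n-1}.
\end{equation}

Now take $\ell=n$. In the first case $1+\Lambda\le2C_0n$, and in the second $N(1-r_0)^{n-1}=\Lambda\ge1$. So in either case, after decreasing $c$,
$$|Z_u|\ge(c/n)^n\omega_{n-1}(1+\Lambda),$$
which is \eqref{1.4}. For a general solution of \eqref{1.1} we apply this to $u(\rho x)$ and let $\rho\uparrow1$. This proves Theorem~\ref{thm2}. Taking $r=1/(8n)$ gives the lower bound in \eqref{1.3}, and so Theorem~\ref{thm1} is proved as well.

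The upper bound in Corollary~\ref{cor} follows from \eqref{1.3} and from \eqref{1.4} with $r=1/2$. For the lower bound, fix a small $0<\alpha<1/2$, let $\ell=\lfloor\alpha n\rfloor\ge2$, and suppose that $\log(M(1/2)/M(1/(8n)))\le e^\ell$. We apply the argument above to $u(x/2)$. Since $1/(16\ell)\ge1/(8n)$, this function has $H(1)\le e^\ell$. In the second case we therefore have $N\ge1$ and $(1-r_0)^{\ell-1}=\Lambda/N\ge e^{-\ell}$, whence $1-r_0\ge e^{-2}$. Thus both \eqref{6.1} and \eqref{6.2} lead to
$$|Z_u|\ge(c/\ell)^n\omega_{n-1}\ge\Bigl(\frac c{\alpha n}\Bigr)^n\omega_{n-1},$$
with $c$ independent of $\alpha$. If $\alpha$ is small enough, this contradicts $|Z_u|\le2\sigma_n$ and \eqref{1.3}. The corollary follows.

\bigskip
\noindent
{\bf Remarks:} The factor $n^{-n}$ has the same source in the two halves of Theorem~\ref{thm1}. Pushing a pole through a tube of radius $w$ requires a degree of size $e^{C/w}$, and the resulting bound $w^{n-2}e^{C/w}$ for the nodal volume is smallest when $w$ is comparable to $1/n$. In the lower bound, Propositions~\ref{local} and \ref{main} lose only $c^n$, and the rest of the loss comes from the radius $(1-r_0)/(200n)$ of the ball in which we know that the growth is stable.

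We have shown that $n(\sigma_n/\omega_{n-1})^{1/n}$ stays between two positive constants, but we do not know whether it has a limit. Also, Lemma~\ref{ext} uses analyticity, and so our proof gives no information about harmonic functions for metrics which are merely smooth.

\end{document}
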